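\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}

\title[Uniqueness of tangent cones away from codimension three]{Singularities of area-minimizing currents: a mass-ratio inequality, decay estimates, and uniqueness of tangent cones away from a set of codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
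Let $T$ be an $n$-dimensional locally area-minimizing rectifiable current in $\R^{n+m}$. Krummel--Wickramasekera and De~Lellis--Minter--Skorobogatova proved that $T$ has a unique tangent cone at $\cH^{n-2}$-a.e.\ point. We lower the exceptional set by a full dimension. Away from a set of Hausdorff dimension at most $n-3$:
\begin{itemize}
\item[1.] the tangent cone is unique, is a sum of planes containing a common $(n-2)$-dimensional subspace, and is approached at a power rate;
\item[2.] the non-planar singularities lie on countably many $(n-2)$-dimensional $C^{1,\alpha}$ submanifolds, and at branch points of density $q$ the order of contact with the tangent plane is at least $1+1/q$.
\end{itemize}
The dimension $n-3$ (for $m\ge3$) and the order $1+1/q$ are optimal for these statements. The proof rests on an inequality bounding the distance of the mass ratio from the integers, which we average against a Frostman measure. The method also shows that every stationary integral $n$-varifold has unique tangent cones away from a set of dimension at most $n-2$.
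\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be an $n$-dimensional locally area-minimizing rectifiable current in an open set $U\subset\R^{n+m}$, with no boundary in $U$. By Almgren's theorem \cite{Alm}, the singular set $\sing T$ has Hausdorff dimension at most $n-2$. Whether $T$ has only one tangent cone at each singular point is a basic open question. White \cite{Whi} showed that it does when $n=2$.

For $n\ge3$, Krummel and Wickramasekera \cite[Theorem~1.1]{KW2}, and independently De~Lellis, Minter and Skorobogatova \cite{DMS}, proved that at $\cH^{n-2}$-a.e.\ point the tangent cone is unique and is a sum of planes. It is also shown in \cite{KW2} that $T$ decays at a power rate to its tangent plane at $\cH^{n-2}$-a.e.\ branch point. (A branch point is a singular point at which some tangent cone is supported on a plane.) These results allow the exceptional set to have dimension $n-2$, the largest possible for $\sing T$ itself. Our main result is that its dimension is at most $n-3$.

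\begin{theorem}\label{main}
Let $n\ge3$ and let $T$ be as above. There is a set $\mathcal E\subset\spt T$ with $\dim_{\cH}\mathcal E\le n-3$ for which the following hold.
\begin{itemize}
\item[(a)] At every $Z\in\spt T\setminus\mathcal E$, the current $T$ has a unique tangent cone $\bC_Z=\sum_{j=1}^pq_j\llbracket P_j\rrbracket$. Here the $q_j$ are positive integers and the $P_j$ are distinct oriented $n$-planes. If $p\ge2$, there is an $(n-2)$-dimensional subspace $L_Z$ with $P_i\cap P_j=L_Z$ for all $i\ne j$. For some $\alpha=\alpha_Z>0$,
\begin{equation}\label{rate}
\rho^{-n-2}\int_{\bB_\rho(Z)}\dist^2(X,Z+\spt\bC_Z)\,d\|T\|(X)=O(\rho^{\alpha})\quad\text{as }\rho\to0 .
\end{equation}
Given $s>n-3$, one can take $\alpha=\alpha(n,m,q,s)$ at $\cH^s$-a.e.\ point of integer density $q$.
\item[(b)] Write $\sing T\setminus\mathcal E=\mathcal B\cup\mathcal S$, where $p=1$ on $\mathcal B$ and $p\ge2$ on $\mathcal S$. Then:
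\begin{itemize}
\item[(i)] $\mathcal S$ is contained in a countable union of embedded $(n-2)$-dimensional submanifolds, each of class $C^{1,\alpha}$ for some $\alpha>0$;
\item[(ii)] at every $Z\in\mathcal B$ of density $q$, \eqref{rate} holds with $\alpha=2/q$.
\end{itemize}
\end{itemize}
\end{theorem}

In particular, the branch points at which there is no power decay to a plane form a set of dimension at most $n-3$. For $n=3$, the tangent cone is unique off a set of dimension zero.

The bound $n-3$ cannot be lowered when $m\ge3$. Indeed, let $\bC\subset\mathbb C^3$ be the Harvey--Lawson special Lagrangian cone over a torus \cite{HL}. Then $\bC\times\R^{n-3}$ is area minimizing, and its tangent cone along $\{0\}\times\R^{n-3}$ is not a sum of planes. This example concerns the form of the cone; we do not know whether uniqueness itself ever fails. The exponent $2/q$ is attained along the entire singular set of $\{w^q=z^{q+1}\}\times\R^{n-2}\subset\mathbb C^2\times\R^{n-2}$.

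Without the minimizing hypothesis we lose exactly one dimension.

\begin{theorem}\label{varifold}
Let $n\ge2$ and let $V$ be a stationary integral $n$-varifold in an open subset of $\R^{n+m}$. At every $Z\in\spt\|V\|$ outside a set of Hausdorff dimension at most $n-2$, $V$ has a unique tangent cone. This cone is a sum of half-planes with a common boundary, and \eqref{rate} holds, with $V$ in place of $T$, for some $\alpha_Z>0$.
\end{theorem}

Both theorems come from the following inequality. Given a subspace $L$ with orthonormal basis $e_1,\dots,e_d$, write $X=x+y$ with $x\in L^\perp$ and $y\in L$. Set
\begin{equation}\label{defD}
\delta^2(X)=|x^\perp|^2+\sum_{j=1}^d|e_j^\perp|^2,\qquad D(V,\Omega)=\int_\Omega\delta^2\,d\|V\| ,
\end{equation}
where $\perp$ on a vector denotes its component normal to the approximate tangent plane at $X$. Thus $D$ measures the failure of $V$ to be a cone invariant along $L$. We write $\theta(Z,\rho)$ for the smoothed mass ratio, defined in Section~\ref{prelim}.

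\begin{theorem}\label{key}
\begin{itemize}
\item[(a)] If $d=n-2$, $T$ is area minimizing in $\bB_2(0)$ and $\|T\|(\bB_2(0))\le\Lambda$, then
\[\dist(\theta(0,1),\Z)\le C(n,m,\Lambda)\,D(T,\bB_2(0)).\]
\item[(b)] If $d=n-1$ and $V$ is a stationary integral varifold in $\bB_2(0)$, then
\[\dist(\theta(0,1),\tfrac12\Z)\le C(n,m)\,D(V,\bB_2(0)).\]
\end{itemize}
\end{theorem}

Theorem~\ref{key} is proved in Section~\ref{sec:key}. In Section~\ref{sec:decay} we deduce that $\theta(Z,\rho)$ converges at a power rate for all $Z$ outside a set of dimension at most $d-1$. Section~\ref{sec:branch} treats the exponent at branch points, and Section~\ref{sec:final} completes the proofs of Theorems~\ref{main} and~\ref{varifold}.

\section{The work of Krummel--Wickramasekera and De~Lellis--Minter--Skorobogatova: a brief comparison}

The proofs in \cite{KW2} and \cite{DMS} follow the strategy of Simon \cite{Sim93} and Wickramasekera \cite{Wic}. They improve the excess of $T$ relative to a cone at those scales where the points of high density leave no large gap along the axis. The iteration stops when a gap appears, and a covering argument shows that the points with gaps at arbitrarily small scales form an $\cH^{n-2}$-null set.

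Our argument differs in two ways. First, in place of the absence of gaps, we need only $n-1$ points of the same density in general position. Second, we iterate the mass ratio rather than the excess. The mass ratio is monotone, so nothing is lost at scales where such points are unavailable, and a positive proportion of good scales suffices. A measure of dimension greater than $n-3$ has such a proportion of good scales at almost every point.

We do not use the excess decay lemmas of \cite{KW2,DMS}. We do use, in an essential way, the height bound found in those papers (Theorem~\ref{height} below), and our induction on the number of sheets is modelled on theirs. The papers \cite{KW2,KW3,KW4} also contain conclusions that we do not strengthen: locally uniform estimates, local finiteness of measure, and asymptotic normal forms at $\cH^{n-2}$-a.e.\ branch point. The normal forms already give the exponent $2/q$ at $\cH^{n-2}$-a.e.\ branch point. Unlike \cite{DMS}, we work only in Euclidean space.

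Several other ideas are borrowed. Inequalities of \L{}ojasiewicz type resembling Theorem~\ref{key}, and their averages over the singular set, appear for multiplicity one classes in Simon's work \cite{Sim95}. Extracting symmetry from the monotonicity formula at points in general position is central to the work of Naber and Valtorta \cite{NV}. Counting good scales is familiar from the theory of mean porosity \cite{KR}. The proof of Theorem~\ref{key}(b) is a variant of Allard's strong constancy lemma \cite{All86}. Lemma~\ref{freq} is a form of the planar frequency monotonicity of \cite{KW1}, proved here with a truncation in the spirit of \cite{CSS}.

For stationary integral varifolds, the recent preprint \cite{OAI} bounds the dimension of the singular set by $n-1$, also starting from a measure on points of equal density. That result gives uniqueness of tangent cones off a set of dimension $n-1$. It is not used here.

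\section{Bounding the distance of the mass ratio from the integers linearly in terms of the failure of cylindrical symmetry}\label{sec:key}

\subsection{Notation and preliminaries}\label{prelim}
We write $\bB_\rho=\bB_\rho(0)$. ``Area minimizing in $\Omega$'' includes having no boundary in $\Omega$. The letter $V$ denotes a stationary integral $n$-varifold, possibly the one associated with $T$. The image of $V$ under $X\mapsto(X-Z)/\rho$ is $V_{Z,\rho}$, and $T_{Z,\rho}$ is defined likewise.

Let $\phi(t)=c_ne^{-1/(1-t)}$ for $t<1$ and $\phi(t)=0$ for $t\ge1$, with $c_n$ chosen so that $\int_{\R^n}\phi(|z|^2)\,dz=1$. Put $\psi=-2\phi'$ and
\[\theta(Z,\rho)=\int\phi(|X|^2)\,d\|V_{Z,\rho}\| .\]
For $f\in C^1_c$, the first variation formula with the field $fX$ gives
\begin{equation}\label{flow}
\rho\,\partial_\rho\int f\,d\|V_{Z,\rho}\|=-\int\nabla f\cdot X^\perp\,d\|V_{Z,\rho}\| .
\end{equation}
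In particular,
\begin{equation}\label{mono}
\rho\,\partial_\rho\theta(Z,\rho)=\int\psi(|X|^2)|X^\perp|^2\,d\|V_{Z,\rho}\| .
\end{equation}
So $\theta(Z,\rho)$ decreases to the density $\Theta(Z)$ as $\rho\downarrow0$. Integrating \eqref{mono} over $[2\rho,4\rho]$ gives the first of the bounds
\begin{equation}\label{pinch}
\int_{\bB_1}|X^\perp|^2\,d\|V_{Z,\rho}\|\le C\big(\theta(Z,4\rho)-\theta(Z,\rho)\big),\qquad\|V_{Z,\rho}\|(\bB_1)\le C\theta(Z,2\rho),
\end{equation}
and the second is immediate.

We use the compactness theorem for area-minimizing currents, which includes convergence of the weights and local Hausdorff convergence of the supports \cite{Sim83}. We also use Almgren's theorems that the singular sets of an area-minimizing $n$-current and of a Dirichlet-minimizing $q$-valued function of $n$ variables have dimension at most $n-2$ \cite{Alm,DS11,DS16}. Near a regular point, such a function is given by $q$ harmonic functions, any two of which are either identical or nowhere equal.

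Given an oriented $n$-plane $P$, write $X=(z,v)\in P\times P^\perp$ and $\pi(X)=z$. Let $B_\rho$ denote balls in $P$, and let $\mathrm C_\rho=\pi^{-1}(B_\rho)$.

\medskip\noindent\textbf{Hypothesis $(\star)$.} $T$ is area minimizing in $\mathrm C_2$, $\spt T\subset\{|v|\le1\}$, $\pi_\#T=q\llbracket B_2\rrbracket$, $\|T\|(\mathrm C_2)\le(q+\frac12)2^n\omega_n$, and $\int_{\mathrm C_2}|v|^2\,d\|T\|\le E^2$.

\begin{theorem}\label{approx}
There are $\varepsilon_0,\gamma\in(0,1)$ and $C$, depending only on $n,m,q$, such that the following hold under Hypothesis~$(\star)$ with $E\le\varepsilon_0$.
\begin{itemize}
\item[(a)] $\sup_{\spt T\cap\mathrm C_1}|v|^2+\int_{\mathrm C_1}|\vec T-\vec P|^2\,d\|T\|\le CE^2$.
\item[(b)] There are a $q$-valued function $u$ on $B_1$ with $\Lip u\le CE^\gamma$ and a set $K\subset B_1$ over which $T$ equals the graph of $u$, with $\mathcal L^n(B_1\setminus K)+\|T\|(\pi^{-1}(B_1\setminus K))\le CE^{2+\gamma}$.
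\item[(c)] For a sequence of such $T_k,E_k,u_k$ with $E_k\to0^+$, a subsequence of $u_k/E_k$ converges in $L^2(B_1)$ to a continuous, locally Dirichlet-minimizing function $w=\sum_l\llbracket w_l\rrbracket$.
\end{itemize}
\end{theorem}

Part (a) is due to Allard \cite{All72} and Hardt--Simon \cite{HS}; see also \cite[Theorem~3.2]{DMS}. Parts (b) and (c) are Almgren's Lipschitz and harmonic approximation theorems \cite[Theorems~2.4 and~2.6]{DS14}, combined with compactness of Dirichlet minimizers.

In the situation of (c), let $\nu_k$ be the image of $\|T_k\|$ under $(z,v)\mapsto(z,v/E_k)$. By (a), the supports of the $\nu_k$ are uniformly bounded over $B_1$. By (b) and (c), $\nu_k$ converges weakly in $\mathrm C_1$ to the measure $\nu$ given by
\begin{equation}\label{nu}
\int f\,d\nu=\int\sum_{l=1}^qf(z,w_l(z))\,dz .
\end{equation}
Note that $\nu$ determines $w$.

\begin{theorem}[{\cite[Theorem~1.2]{KW2}}]\label{height}
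Given $q,p$ and $\kappa_0$, there are $\varepsilon_1>0$ and $C$, depending also on $n,m$, with the following property. Let $T$ be area minimizing in $\mathrm C_1$ with bounded support, $\pi_\#T=q\llbracket B_1\rrbracket$ and $\int|\vec T-\vec P|^2\,d\|T\|<\varepsilon_1^2$. Let $\Pi$ be the union of distinct oriented affine planes $P_1,\dots,P_p$ such that
\[|\vec P_i-\vec P|<\varepsilon_1,\qquad|\vec P_i-\vec P_j|\le\kappa_0\inf_{X\in P_i\cap\mathrm C_1}\dist(X,P_j)\quad(i\ne j).\]
Then $\sup_{\spt T\cap\mathrm C_{1/2}}\dist^2(X,\Pi)\le C\int_{\mathrm C_1}\dist^2(X,\Pi)\,d\|T\|$.
\end{theorem}

\subsection{Reduction to a region away from the axis}
Fix $L$ of dimension $d\in\{n-2,n-1\}$, and put $c=n-d$. With $X=x+y$ as in \eqref{defD}, set
\[r=|x|,\qquad\varsigma(X)=\big((r-1)^2+|y|^2\big)^{1/2},\qquad\bA_\sigma=\{\varsigma<\sigma\}\quad(0<\sigma\le\tfrac12).\]
Fix a smooth function $G(r,y)\ge0$, supported in the ball of radius $1/8$ about $(1,0)$, with $\int_{\R^c\times\R^d}G(|\xi|,y)\,d\xi\,dy=1$. Define
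\[g(X)=G(r,y),\qquad\kappa(V)=\int g\,d\|V\| .\]
We write $\dv_V$ for the tangential divergence, and note that
\begin{equation}\label{divx}
\dv_Vx=c+\textstyle\sum_j|e_j^\perp|^2 .
\end{equation}

\begin{lemma}\label{reduce}
If $V$ is stationary in $\bB_2$, then $|\theta(0,1)-\kappa(V)|\le C(n,m)\,D(V,\bB_2)$.
\end{lemma}

\begin{proof}
The function $f(\xi,y)=\phi(|\xi|^2+|y|^2)-G(|\xi|,y)$ on $\R^c\times\R^d$ is smooth, has integral zero, and has compact support in the ball of radius $2$. It is therefore the divergence of a smooth field with compact support in that ball. After averaging over $O(c)$, this field has the form $a_0(|\xi|,y)\xi+\sum_ja_j(|\xi|,y)e_j$, where each $a_i(r,y)$ is smooth and even in $r$. Thus
\[ca_0+r\partial_ra_0+\textstyle\sum_j\partial_{y_j}a_j=f .\]

On $\R^{n+m}$ put $F=a_0(r,y)x+\sum_ja_j(r,y)e_j$. By \eqref{divx},
\[\dv_VF=f+a_0\sum_j|e_j^\perp|^2-(\nabla a_0)^\perp\cdot x^\perp-\sum_j(\nabla a_j)^\perp\cdot e_j^\perp .\]
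Each $\nabla a_i=(r^{-1}\partial_ra_i)x+\sum_j(\partial_{y_j}a_i)e_j$ has bounded coefficients, so $|(\nabla a_i)^\perp|\le C\delta$. Hence $\dv_VF=\phi(|X|^2)-g+O(\delta^2)$. Integrating proves the lemma.
\end{proof}

The next lemma shows that the height excess in a thin torus controls that in a thicker one.

\begin{lemma}\label{spread}
Let $0<\tau<\sigma'<\sigma\le\frac12$, let $V$ be stationary in $\bA_\sigma$, and let $P\supset L$ be an $n$-plane. Then
\[\int_{\bA_{\sigma'}}|v|^2\,d\|V\|\le C\int_{\bA_\tau}|v|^2\,d\|V\|+C\,D(V,\bA_\sigma),\qquad C=C(n,m,\tau,\sigma',\sigma).\]
\end{lemma}

\begin{proof}
The unit field $\nabla\varsigma=\varsigma^{-1}\big((r-1)x/r+y\big)$ satisfies $|(\nabla\varsigma)^\perp|\le C\delta$ and $|v\cdot\nabla\varsigma|\le2|v|^2$. On $\{\tau/2\le\varsigma<\sigma\}$, both $|v|$ and $|\dv_V\nabla\varsigma|$ are bounded. Hence, for smooth $h\ge0$ with compact support in $(\tau/2,\sigma)$,
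\[\dv_V\big(|v|^2h(\varsigma)\nabla\varsigma\big)\le(h'+C_0h)|v|^2+C(h+|h'|)\delta^2 ,\]
with $C_0$ independent of $h$.

Take $h(t)=\chi(t)e^{-(C_0+1)t}$, where the cutoff $\chi$ equals $1$ on $[\tau,\sigma']$ and is non-increasing on $[\tau,\sigma)$. Then $h'+C_0h\le-h$ on $[\tau,\sigma)$, and integrating gives the result.
\end{proof}

\subsection{The inequality for area-minimizing currents}
In this subsection $d=n-2$.

\begin{lemma}\label{classify}
Let $T$ be area minimizing in $\bA_\sigma$, with $x\wedge\vec T=0$ and $e_j\wedge\vec T=0$ for all $j$, $\|T\|$-a.e. Then $T=\sum_{i=1}^pq_i\llbracket P_i\rrbracket$ in $\bA_\sigma$. Here $p\ge0$, the $q_i$ are positive integers, and the $P_i\supset L$ are oriented $n$-planes, any two of which meet exactly in $L$.
\end{lemma}

\begin{proof}
Let $F$ be one of the fields $x,e_j$. For a test form $\omega$, Cartan's formula gives $T(\mathcal L_F\omega)=T(\iota_Fd\omega)+\partial T(\iota_F\omega)=0$. So $T$ is invariant under the local flows of these fields.

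The orbits of these flows are the $(n-1)$-dimensional balls $\bA_\sigma\cap\{x/|x|=\text{const}\}$. The singular set is a union of orbits and has dimension at most $n-2$, so it is empty. Thus $\spt T=\bA_\sigma\cap\{x/|x|\in\Gamma\}$ for a compact embedded one-dimensional submanifold $\Gamma$ of $\mathbb S^{m+1}$. By minimality, $\Gamma$ is a disjoint union of great circles. The constancy theorem gives the multiplicities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}(a)]
By Lemma~\ref{reduce}, it suffices to show that $\dist(\kappa(T),\Z)\le C\,D(T,\bA_{1/2})$. Call a sequence $(T_k)$ \emph{violating} if, for some $\sigma\in(\frac14,\frac12]$:
\begin{itemize}
\item the $T_k$ are area minimizing in $\bA_\sigma$ with uniformly bounded mass;
\item $\kappa(T_k)\notin\Z$, and $\kappa(T_k)$ converges;
\item $D_k:=D(T_k,\bA_\sigma)=o\big(\dist(\kappa(T_k),\Z)\big)$.
\end{itemize}
If the inequality fails, a violating sequence exists. We derive a contradiction, passing to subsequences without relabelling.

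\medskip\noindent\textbf{Step 1:} \emph{A minimal violating sequence converges to a plane.}
A violating sequence has $D_k\to0$. Since $|e\wedge\vec T_k|=|e^\perp|$ for every vector $e$, a subsequence converges to a current $\sum_{i=1}^pq_i\llbracket P_i\rrbracket$ as in Lemma~\ref{classify}. Hence $q=\lim\kappa(T_k)=\sum q_i$ is an integer. It is positive, since otherwise $\spt T_k$ would eventually miss $\spt g$ and $\kappa(T_k)$ would vanish.

Choose a violating sequence with $q$ as small as possible, over all $\sigma$, and fix $\frac14<\tau<\sigma'<\sigma$. Then the following cannot happen along any subsequence:
\begin{equation}\label{split}
\begin{gathered}
T_k\llcorner\bA_\tau=T_k^1+\dots+T_k^p\ \text{ with }p\ge2,\text{ where the }T_k^i\text{ have}\\
\text{disjoint supports in }\bA_\tau\text{ and }\kappa(T_k^i)\to q_i>0 .
\end{gathered}
\end{equation}
Indeed, each $T_k^i$ would be area minimizing in $\bA_\tau$, with $D(T_k^i,\bA_\tau)\le D_k$. Since $\dist(\cdot,\Z)$ is subadditive, some $i$ would satisfy $\dist(\kappa(T_k^i),\Z)\ge p^{-1}\dist(\kappa(T_k),\Z)$ for infinitely many $k$. This gives a violating sequence with limit $q_i<q$.

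If the limit current had two or more planes, convergence of the supports would yield \eqref{split}. So $T_k\to q\llbracket P\rrbracket$ for a single plane $P\supset L$.

\medskip\noindent\textbf{Step 2:} \emph{The height excess dominates $D_k$.}
Let $E_k^2$ be the minimum of $\int_{\bA_\tau}\dist^2(X,P')\,d\|T_k\|$ over $n$-planes $P'\supset L$. Then $E_k\to0$, and the minimizing planes converge to $P$. Rotations fixing $L$ pointwise preserve $\kappa$, $D$ and $\bA_\sigma$. Applying such rotations, tending to the identity, we may assume that the minimum is attained at $P$.

Write $X=(z,v)$ and $z=(\xi,y)$, so that $x=(\xi,v)$. By Lemma~\ref{spread},
\[\int_{\bA_{\sigma'}}|v|^2\,d\|T_k\|\le C(E_k^2+D_k).\]
Let $\Omega=P\cap\bA_{\sigma'}$, and consider $T_k\llcorner\bA_{\sigma'}$, on whose support $|v|\to0$ uniformly. Over any ball compactly contained in $\Omega$, this current satisfies Hypothesis~$(\star)$ for large $k$, after translating and rescaling, with $E^2=C(E_k^2+D_k)$. (Competitors in the full cylinder can be retracted into $\bA_{\sigma'}$ without increasing mass.) For large $k$, the set $\spt T_k\cap\bA_\tau$ lies over a fixed compact subset of $\Omega$, which we cover by the concentric quarters of finitely many such balls.

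We have $g(z,v)=g(z,0)+O(|v|^2)$ and $1=\langle\vec T_k,\vec P\rangle+\frac12|\vec T_k-\vec P|^2$. Also
\[\int_{\bA_{\sigma'}}g(z,0)\langle\vec T_k,\vec P\rangle\,d\|T_k\|=q\int_Pg=q .\]
Theorem~\ref{approx}(a) therefore gives $|\kappa(T_k)-q|\le C(E_k^2+D_k)$. Since the sequence is violating, it follows that $E_k>0$ for large $k$ and
\begin{equation}\label{small}
D_k=o(E_k^2).
\end{equation}

\medskip\noindent\textbf{Step 3:} \emph{The blow-up consists of linear functions with disjoint graphs.}
Let $\nu_k$ be the image of $\|T_k\|\llcorner\bA_{\sigma'}$ under $(z,v)\mapsto(z,v/E_k)$. Apply Theorem~\ref{approx}(c) on a countable cover of $\Omega$ by balls. We obtain $\nu_k\to\nu$ in $\Omega\times P^\perp$, where $\nu$ is given by \eqref{nu} for a locally Dirichlet-minimizing $w$ on $\Omega$. The local limits agree on overlaps because $\nu$ determines $w$.

For $f\in C_c^\infty(\Omega\times P^\perp)$ put $f_k(z,v)=f(z,v/E_k)$, so that $|\nabla f_k|\le C/E_k$. The first variation formula with the fields $f_ke_j$ and $f_kx$, together with \eqref{divx}, gives
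\[\Big|\int\partial_{y_j}f\,d\nu_k\Big|+\Big|\int(2f+\xi\cdot\partial_\xi f+v\cdot\partial_vf)\,d\nu_k\Big|\le C\Big(\frac{D_k^{1/2}}{E_k}+D_k\Big).\]
By \eqref{small}, both integrals vanish in the limit. Hence $t^2\int f(t\xi,y+y',tv)\,d\nu$ is constant for $(t,y')$ near $(1,0)$. By \eqref{nu}, this says that $w$ is independent of $y$ and homogeneous of degree one in $\xi$.

The singular set of $w$ is therefore a union of $(n-1)$-dimensional balls, so it is empty. Locally, $w$ is then given by harmonic functions of $\xi\in\R^2$ that are homogeneous of degree one, and such functions are linear. The unordered $q$-tuple of these linear maps is locally constant on the connected set $\Omega$. Thus
\[w(\xi,y)=\sum_{i=1}^pq_i\llbracket A_i\xi\rrbracket\]
with distinct linear maps $A_i$. As $w$ has no singular points, $A_i\xi\ne A_j\xi$ whenever $i\ne j$ and $\xi\neq0$.

\medskip\noindent\textbf{Step 4:} \emph{The current splits.}
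Let $P_k^i=\{v=E_kA_i\xi\}$ and $\Pi_k=\bigcup_iP_k^i$. For non-negative $\chi\in C_c(\Omega)$,
\begin{equation}\label{fine}
E_k^{-2}\int_{\bA_{\sigma'}}\chi(z)\dist^2(X,\Pi_k)\,d\|T_k\|\le\int\chi(z)\min_i|v-A_i\xi|^2\,d\nu_k\to0 .
\end{equation}
If $p=1$, this contradicts the definition of $E_k$. So $p\ge2$.

For $i\ne j$ we have $|\vec P_k^i-\vec P_k^j|\le CE_k$. Moreover, the points of $P_k^i$ lying over $\Omega$ are at distance at least $c_1E_k$ from $P_k^j$, with $c_1>0$ independent of $k$. So Theorem~\ref{height} applies over each of our finitely many balls, with $\kappa_0$ independent of $k$. Together with \eqref{fine}, it gives
\[\sup_{\spt T_k\cap\bA_\tau}\dist(X,\Pi_k)=o(E_k).\]

Let $T_k^i$ be the part of $T_k\llcorner\bA_\tau$ within distance $c_1E_k/8$ of $P_k^i$. For large $k$, these currents have disjoint supports and sum to $T_k\llcorner\bA_\tau$. Since $\nu_k\to\nu$, we have $\kappa(T_k^i)\to q_i$. This is \eqref{split}, which is the desired contradiction.
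\end{proof}

\subsection{The inequality for stationary integral varifolds}

\begin{proof}[Proof of Theorem~\ref{key}(b)]
Now $d=n-1$. Write $D=D(V,\bB_2)$, which we may assume finite. By Lemma~\ref{reduce}, it suffices to show that $\dist(2\kappa(V),\Z)\le CD$.

The map $\mathbf p(X)=(r,y)$ sends $\bA_{1/2}$ to the ball $B\subset\R^n$ of radius $\frac12$ about $z_0=(1,0)$. The vectors $\nabla r,e_1,\dots,e_{n-1}$ are orthonormal and their normal components are $O(\delta)$. So the tangential Jacobian of $\mathbf p$ is $1+O(\delta^2)$. Let $M(z)$ be the number of preimages of $z$, counted with the multiplicity of $V$. By the area formula, $M\in L^1(B)$ is integer-valued a.e., and for $h\in C_c(B)$
\begin{equation}\label{area}
\Big|\int h\circ\mathbf p\,d\|V\|-\int hM\Big|\le CD\sup|h| .
\end{equation}

Given $F=(F_0,\dots,F_{n-1})\in C_c^1(B;\R^n)$, consider the field $(F_0\circ\mathbf p)\nabla r+\sum_j(F_j\circ\mathbf p)e_j$. By \eqref{divx}, $\dv_V\nabla r=O(\delta^2)$. So this field has tangential divergence $(\dv F)\circ\mathbf p+O(\delta^2\sup|\nabla F|)$. Stationarity and \eqref{area} give
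\begin{equation}\label{const}
\Big|\int M\dv F\Big|\le CD\sup|\nabla F| .
\end{equation}
By the Hahn--Banach and Riesz theorems, $\int M\dv F=\int\nabla F:d\mu$ for a matrix-valued measure $\mu$ of total mass at most $CD$.

Put $\eta(w)=2G(z_0+w)$, which has integral one, and $\eta_t=t^{-n}\eta(\cdot/t)$. For $|z-z_0|<\frac18$ and $0<t\le1$, let $M_t(z)=\int M(w)\eta_t(w-z)\,dw$. By \eqref{area}, $M_1(z_0)=2\kappa(V)+O(D)$. The difference $\eta(\cdot-z)-\eta(\cdot-z_0)$ is the divergence of a field bounded in $C^1_c(B)$. So \eqref{const} gives $M_1(z)=2\kappa(V)+O(D)$ uniformly in $z$.

Next, $\eta_t-\eta_1=\dv\int_t^1w\,\eta_\tau(w)\,d\tau/\tau$. Hence
\[M_t(z)-M_1(z)=\int K_t(w-z):d\mu(w),\qquad K_t=\int_t^1\tau^{-n}K(\cdot/\tau)\,\frac{d\tau}\tau,\quad K=\nabla(w\eta).\]
The function $K$ is smooth, compactly supported and has mean zero. Therefore $|K_t|\le C|w|^{-n}$, $|\nabla K_t|\le C|w|^{-n-1}$ and $|\widehat{K_t}|\le C$, uniformly in $t$. The Calder\'on--Zygmund weak type estimate \cite[Chapter~II]{Ste} gives $\mathcal L^n\{|M_t-M_1|>\lambda\}\le CD/\lambda$ for all $\lambda>0$.

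Letting $t\to0$, the same bound holds with $M$ in place of $M_t$. So there is a point $z$ with $M(z)\in\Z$ and $|M(z)-M_1(z)|\le CD$. This completes the proof.
\end{proof}

\section{Power decay of the mass ratio away from a set of dimension $d-1$}\label{sec:decay}

\subsection{An averaging lemma}
Given an integer $b$, a \emph{$k$-cube} in $\R^N$ is a set $b^{-k}(z+[0,1)^N)$ with $z\in\Z^N$. We write $Q_k(Z)$ for the $k$-cube containing $Z$.

\begin{lemma}\label{average}
Let $1\le d\le N$ and $s>d-1$. There is an integer $b=b(N,d,s)\ge12$, and for each $\Gamma>0$ a number $\alpha=\alpha(N,d,s,\Gamma)>0$, with the following property. Let $1\ge f_0\ge f_1\ge\dots\ge0$ be Borel functions on a Borel set $S\subset\R^N$. Suppose that
\begin{equation}\label{hyp}
f_k(Z_0)\le\Gamma\sum_{i=0}^d(f_{k-1}-f_k)(Z_i)
\end{equation}
whenever $k\ge1$ and $Z_0,\dots,Z_d\in S$ lie in one $k$-cube and satisfy
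\begin{equation}\label{span}
\dist\big(Z_i,\operatorname{aff}\{Z_0,\dots,Z_{i-1}\}\big)\ge b^{-k-1}\qquad(1\le i\le d).
\end{equation}
Then $\sup_kb^{\alpha k}f_k(Z)<\infty$ for $\cH^s$-a.e.\ $Z\in S$.
\end{lemma}

\begin{proof}
The $b^{-k-1}$-neighbourhood of an affine $(d-1)$-plane meets at most $C_0b^{d-1}$ of the $(k+1)$-cubes in a given $k$-cube, where $C_0=C_0(N)\ge1$. Put $t=(s+d-1)/2$ and choose $b\ge12$ with $4C_0b^{d-1}\le b^t$. Set
\[\Gamma'=\Gamma(1+db^N),\qquad\lambda=\frac{\Gamma'}{1+\Gamma'},\qquad\alpha=\frac{(s-t)\log(1/\lambda)}{2N\log b}.\]

Suppose that the Borel set where $\sup_kb^{\alpha k}f_k=\infty$ has positive $\cH^s$ measure. By Frostman's lemma \cite[Theorem~8.8]{Mat}, it carries a probability measure $\mu$, concentrated on one $0$-cube, with $\mu(Q)\le Cb^{-ks}$ for every $k$-cube $Q$. We consider only cubes of positive measure.

Call a $k$-cube $Q$ \emph{thin} if some affine $(d-1)$-plane $H$ satisfies
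\[\mu\{Z\in Q:\dist(Z,H)\ge b^{-k-1}\}\le b^{-N}\mu(Q),\]
and call it \emph{spread} otherwise. Let $J_k(Z)$ be the number of spread cubes among $Q_1(Z),\dots,Q_k(Z)$, with $J_0=0$. Note that $J_k$ is constant on each $k$-cube.

\medskip\noindent\textbf{Step 1:} \emph{A positive proportion of the cubes are spread.}
Let $Q'$ range over the $b^N$ children of $Q$. By the Cauchy--Schwarz inequality, $\sum\mu(Q')^{1/2}\le b^{N/2}\mu(Q)^{1/2}$. If $Q$ is thin, we treat separately the children that meet the neighbourhood of $H$ and those that do not. This gives
\[\sum\mu(Q')^{1/2}\le\big((C_0b^{d-1})^{1/2}+1\big)\mu(Q)^{1/2}\le b^{t/2}\mu(Q)^{1/2}.\]

Define $Y_k(Z)=b^{-(tk+NJ_k(Z))/2}\mu(Q_{k+1}(Z))^{-1/2}$. The two bounds show that $\int_QY_k\,d\mu\le\int_QY_{k-1}\,d\mu$ for each $k$-cube $Q$. Hence $\int Y_k\,d\mu\le b^{N/2}$ for all $k$.

By Markov's inequality and the Borel--Cantelli lemma, $\mu$-a.e.\ point satisfies $Y_k\le k^2$ for all large $k$. Since $\mu(Q_{k+1})\le Cb^{-ks}$, it follows that
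\begin{equation}\label{many}
\liminf_{k\to\infty}J_k/k\ge(s-t)/N\qquad\mu\text{-a.e.}
\end{equation}

\medskip\noindent\textbf{Step 2:} \emph{The average of $f_k$ drops on each spread cube.}
Let $Q$ be a spread $k$-cube, let $h=f_{k-1}-f_k$, and let $\bar h$ be the $\mu$-average of $h$ over $Q$. The set $\{h>b^N\bar h\}\cap Q$ has measure at most $b^{-N}\mu(Q)$. Since $Q$ is spread, every affine subspace of dimension at most $d-1$ is at distance at least $b^{-k-1}$ from some point of $Q\cap S$ at which $h\le b^N\bar h$.

Given any $Z_0\in Q\cap S$, we can therefore choose $Z_1,\dots,Z_d$ successively so that \eqref{span} holds and $h(Z_i)\le b^N\bar h$ for $i\ge1$. By \eqref{hyp}, $f_k(Z_0)\le\Gamma\big(h(Z_0)+db^N\bar h\big)$. Integrating in $Z_0$ gives $\int_Qf_k\,d\mu\le\Gamma'\int_Q(f_{k-1}-f_k)\,d\mu$, that is,
\[\int_Qf_k\,d\mu\le\lambda\int_Qf_{k-1}\,d\mu .\]

On thin cubes we simply use $f_k\le f_{k-1}$. Summing over all $k$-cubes,
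\[\int\lambda^{-J_k}f_k\,d\mu\le\int\lambda^{-J_{k-1}}f_{k-1}\,d\mu\le\dots\le1 .\]
As in Step~1, $\mu$-a.e.\ point satisfies $f_k\le k^2\lambda^{J_k}$ for all large $k$. By \eqref{many} and the choice of $\alpha$, $b^{\alpha k}f_k\to0$ $\mu$-a.e. This contradicts the choice of $\mu$.
\end{proof}

\subsection{Decay of the mass ratio}

\begin{proposition}\label{decay}
Assume one of the following:
\begin{itemize}
\item $V$ is associated with an area-minimizing current, $d=n-2\ge1$ and $q\in\Z$;
\item $V$ is a stationary integral varifold, $d=n-1\ge1$ and $q\in\frac12\Z$.
\end{itemize}
For each $s>d-1$ there is $\alpha=\alpha(n,m,q,s)>0$ such that $\theta(Z,\rho)-q=O(\rho^{2\alpha})$ as $\rho\to0$, for $\cH^s$-a.e.\ $Z$ with $\Theta(Z)=q$.
\end{proposition}

\begin{proof}
Let $N=n+m$ and let $b$ be as in Lemma~\ref{average}. The set $\{\Theta=q\}$ is a countable union of Borel sets
\[S=\{Z:\Theta(Z)=q,\ \bB_{2\rho_0}(Z)\subset U,\ \theta(Z,\rho_0)\le q+\tfrac14\}.\]
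Fix one of them and dilate so that $\rho_0=\sqrt N$. Let $\rho_k=\sqrt Nb^{-k}$, which is the diameter of a $k$-cube, and put $f_k=\theta(\cdot,\rho_k)-q$ on $S$. It suffices to verify \eqref{hyp} with $\Gamma=\Gamma(n,m,q,b)$. Lemma~\ref{average} and the monotonicity of $\theta$ then give the result.

Let $Z_0,\dots,Z_d\in S$ lie in a $k$-cube and satisfy \eqref{span}. Put $\widetilde V=V_{Z_0,\rho_k}$ and $Y_i=(Z_i-Z_0)/\rho_k$, so that $|Y_i|\le1$. Let $L$ be the span of $Y_1,\dots,Y_d$. By \eqref{span}, every unit vector in $L$ is a combination of the $Y_i$ with coefficients bounded by $C(N,b)$. Since $Y_i^\perp=X^\perp-(X-Y_i)^\perp$ and $x=X-y$, we obtain
\[\delta^2(X)\le C\sum_{i=0}^d|(X-Y_i)^\perp|^2\qquad\text{in }\bB_2 .\]
Now $\bB_2\subset\bB_3(Y_i)$ and $12\rho_k\le\rho_{k-1}$. Applying \eqref{pinch} at $Z_i$ with radius $3\rho_k$ gives
\[D(\widetilde V,\bB_2)\le C\sum_{i=0}^d(f_{k-1}-f_k)(Z_i).\]

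Also $\|\widetilde V\|(\bB_2)\le C(q+1)$ by \eqref{pinch}. Finally, $0\le f_k(Z_0)\le\frac14$, so $f_k(Z_0)$ equals the distance of $\theta(Z_0,\rho_k)$ from $\Z$, or from $\frac12\Z$ in the second case. Theorem~\ref{key} now gives \eqref{hyp}.
\end{proof}

\section{Branch points of slow decay}\label{sec:branch}

Let $T$ be area minimizing, and suppose that $q\llbracket P_Z\rrbracket$ is its unique tangent cone at $Z$. Define
\[\epsilon_Z(\rho)^2=\int_{\bB_1}\dist^2(X,P_Z)\,d\|T_{Z,\rho}\|,\qquad\beta(Z)=\sup\{\beta:\epsilon_Z(\rho)=O(\rho^\beta)\text{ as }\rho\to0\}.\]
Let $\hat\epsilon_Z(\rho)$ be the infimum of the quantity defining $\epsilon_Z(\rho)$ when $P_Z$ is replaced by an arbitrary $n$-dimensional subspace. In coordinates $X=(z,v)$ relative to $P=P_Z$, put
\[H(\rho)=\int\psi(|X|^2)|v|^2\,d\|T_{Z,\rho}\| .\]
Then $C^{-1}\epsilon_Z(\rho/2)^2\le H(\rho)\le C\epsilon_Z(\rho)^2$.

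\subsection{Frequency at a point of power decay}

\begin{lemma}\label{freq}
Suppose that $\beta_0=\beta(Z)\in(0,\infty)$. As $\rho\to0$, we have $H(\rho)=O(\rho^{2\beta_0})$ and $H(t\rho)/H(\rho)\to t^{2\beta_0}$ for each $t>0$. Moreover, $\epsilon_Z(t\rho)\le Ct^{\beta_0/2}\epsilon_Z(\rho)$ for all $t\in(0,1]$ and all small $\rho$.
\end{lemma}

\begin{proof}
For small $\rho$, the restriction of $T_{Z,\rho}$ to $\mathrm C_2\cap\{|v|<1\}$ satisfies Hypothesis~$(\star)$ with $E=C\epsilon_Z(3\rho)$. All integrals below are over $\mathrm C_1$ with respect to its weight. We write $\phi,\psi$ for $\phi(|X|^2),\psi(|X|^2)$, and a dot for $\rho\,d/d\rho$. Set
\[W=\theta(Z,\rho)-q\ge0,\qquad I=-\int\psi\,v\cdot X^\perp .\]
By \eqref{mono} and the Cauchy--Schwarz inequality, $I^2\le H\dot W$. By \eqref{flow}, Theorem~\ref{approx}(a) and the bound $|X^\perp|\le|v|+C|\vec T-\vec P|$,
\[\dot H=2I-2\int\psi'|v|^2|X^\perp|^2=2I+O(E^4).\]

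The first variation formula with the field $\phi v$ gives $\int\phi\dv_Tv=H+I$. In terms of principal angles one checks that $\dv_Tv=|\vec T-\vec P|^2+O(|\vec T-\vec P|^4)$. By Theorem~\ref{approx}(a) and (b), $\int|\vec T-\vec P|^4\le CE^{2+\gamma}$. Since $\phi(|z|^2)=\phi+\frac12\psi|v|^2+O(|v|^4)$, we obtain
\[\theta+\tfrac12H+O(E^4)=\int\phi(|z|^2)=q+\tfrac12\int\phi(|z|^2)|\vec T-\vec P|^2=q+\tfrac12(H+I)+O(E^{2+\gamma}).\]
Thus $2W=I+O(E^{2+\gamma})$.

Choose $\beta<\beta_0<a$ so close together that $\varkappa=(2+\gamma)\beta-2a>0$. Then $E^{2+\gamma}=O(\rho^{2a+\varkappa})$. Put
\[H_*=H+\rho^{2a},\qquad I_*=I+a\rho^{2a},\qquad W_*=W+\tfrac a2\rho^{2a},\qquad\cN=2W_*/H_*>0 .\]
By Cauchy--Schwarz, $I_*^2\le H_*\dot W_*$. The estimates above give $I_*/H_*=\cN+O(\rho^\varkappa)$ and $\dot H_*/H_*=2\cN+O(\rho^\varkappa)$. Hence
\[\dot\cN=\frac{2\dot W_*}{H_*}-\cN\frac{\dot H_*}{H_*}\ge2\Big(\frac{I_*}{H_*}\Big)^2-2\cN^2-C\rho^\varkappa\cN\ge-C\rho^\varkappa\cN .\]

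So $\cN$ has a finite limit $\cN_0$ as $\rho\to0$, and $\cN\ge\cN_0-C\rho^\varkappa$. Integrating $\dot H_*/H_*$ shows that $H_*=O(\rho^{2\cN_0})$ and $\log H_*/\log\rho\to2\cN_0$. Since $a>\beta_0$, the definition of $\beta_0$ forces $\cN_0=\beta_0$, and consequently $H/H_*\to1$. The remaining assertions follow from $\dot H_*/H_*\to2\beta_0$.
\end{proof}

\subsection{Dimension reduction}

\begin{proposition}\label{slow}
Let $\mathcal F_q$ be the set of points $Z$ as above with $0<\beta(Z)<1/q$. Then $\dim_{\cH}\mathcal F_q\le n-3$.
\end{proposition}

\begin{proof}
\textbf{Step 1:} \emph{Blow-ups at a point of $\mathcal F_q$.}
Let $Z\in\mathcal F_q$, $\beta_0=\beta(Z)$ and $\rho_k\to0$. Put $T_k=T_{Z,\rho_k}$ and $E_k^2=H(\rho_k)$. By Lemma~\ref{freq}, Theorem~\ref{approx} applies over every ball in $P$, with $E$ a constant multiple of $E_k$. Along a subsequence we obtain a locally Dirichlet-minimizing $w$ on $P$ with
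\[\int\psi(|z|^2/t^2)|w|^2\,dz=t^{n+2+2\beta_0}\qquad\text{for all }t>0 .\]
The monotone Almgren frequency of $w$ at the origin therefore tends to $1+\beta_0$ at both small and large radii. So it is constant, and $w$ is non-zero and homogeneous of degree $1+\beta_0$ \cite[Section~3.4]{DS11}. The average of $w$ is harmonic and homogeneous of a degree in $(1,2)$, so it vanishes.

Suppose that $\zeta_k\to\zeta\in P$, and that $\Pi_k$ are affine $n$-planes converging to $P$. We claim that, for $t>0$,
\begin{equation}\label{lsc}
\int_{B_{t/2}(\zeta)}|w|^2\le2\liminf_{k\to\infty}E_k^{-2}\int_{\bB_t(\zeta_k)}\dist^2(X,\Pi_k)\,d\|T_k\| .
\end{equation}
Write $\Pi_k$ as the graph of an affine function $\ell_k$, so that $2\dist^2(X,\Pi_k)\ge|v-\ell_k(z)|^2$ for large $k$. If the right side of \eqref{lsc} is finite, then \eqref{nu} shows that $\ell_k/E_k$ is bounded along a subsequence realizing the lower limit. Passing to a limit $\ell$, the right side is at least $\int_{B_{t/2}(\zeta)}\sum_l|w_l-\ell|^2$. This is at least the left side, because $w$ has average zero.

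Since $w\not\equiv q\llbracket0\rrbracket$ on $B_{1/2}$, \eqref{lsc} with $\zeta_k=0$ and $t=1$ shows that $\hat\epsilon_Z(\rho)/\epsilon_Z(\rho)$ is bounded away from zero as $\rho\to0$. By Lemma~\ref{freq}, every $Z\in\mathcal F_q$ therefore satisfies, for some integer $j$,
\begin{equation}\label{unif}
\epsilon_Z(t\rho)\le j\,t^{1/j}\,\hat\epsilon_Z(\rho)\qquad(0<t\le1,\ 0<\rho\le1/j).
\end{equation}

\medskip\noindent\textbf{Step 2:} \emph{Blow-up at a density point.}
Suppose that $\cH^s(\mathcal F_q)>0$ for some $s>n-3$. Then for some $j$, the subset $F\subset\mathcal F_q$ on which \eqref{unif} holds has $\cH^s(F)>0$. By \cite[2.10.19]{Fed}, there are $Z\in F$ and $\rho_k\to0$ with $\liminf\rho_k^{-s}\cH^s_\infty(F\cap\bB_{\rho_k}(Z))>0$. Take $w$ as in Step~1. Along a subsequence, the closures of $\rho_k^{-1}(F-Z)\cap\bB_1$ converge to a compact set $F_\infty\subset P$ with $\cH^s_\infty(F_\infty)>0$.

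Let $\zeta\in F_\infty$, and choose $Z_k\in F$ with $\zeta_k=(Z_k-Z)/\rho_k\to\zeta$. By Theorem~\ref{approx}(a), $\dist(\zeta_k,P)\le CE_k$. Using $P$ as a competitor gives $\hat\epsilon_{Z_k}(\rho_k)\le CE_k$. Hence $\epsilon_{Z_k}(t\rho_k)\le Ct^{1/j}E_k$ by \eqref{unif}. In particular, the planes $\Pi_k=\zeta_k+P_{Z_k}$ converge to $P$, and \eqref{lsc} gives
\[\int_{B_{t/2}(\zeta)}|w|^2\le Ct^{n+2+2/j}\qquad(0<t\le1).\]
So $w(\zeta)=q\llbracket0\rrbracket$, and the frequency of $w$ at $\zeta$ is at least $1+1/j$. By homogeneity, it is at most $1+\beta_0<1+1/q$.

We now apply Almgren's stratification for Dirichlet minimizers \cite{Alm,FMS}. It states that, outside a set of dimension at most $n-3$, each point where $w=q\llbracket0\rrbracket$ has a tangent function invariant along an $(n-2)$-dimensional subspace. This tangent function is non-zero, Dirichlet minimizing, and homogeneous of degree equal to the frequency at the point.

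By the classification in two variables \cite[Proposition~5.1]{DS11}, that degree is a fraction with denominator at most $q$. No such fraction lies in $(1,1+1/q)$. Hence $\dim_{\cH}F_\infty\le n-3$, a contradiction.
\end{proof}

\section{Uniqueness of tangent cones and structure of the singular set away from the exceptional set}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{main}(a) and Theorem~\ref{varifold}]
Let $d=n-2$ for $T$ and $d=n-1$ for $V$. Let $\mathcal E_0$ be the set of points of the support at which no tangent cone is invariant along a $d$-dimensional subspace. By Almgren's stratification theorem \cite[2.26--2.27]{Alm}, $\dim_{\cH}\mathcal E_0\le d-1$.

At a point outside $\mathcal E_0$, some tangent cone has the asserted form. For $T$ this follows from Lemma~\ref{classify}. For $V$ it holds because a one-dimensional integral cone is a finite sum of rays with integer multiplicities. The density $q$ at such a point lies in $\Z$ or $\frac12\Z$, respectively.

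Let $\mathcal E_1$ be the set of points outside $\mathcal E_0$ at which $\theta(Z,\rho)-\Theta(Z)$ is not $O(\rho^{2\alpha})$ for any $\alpha>0$. By Proposition~\ref{decay}, $\cH^s(\mathcal E_1)=0$ for every $s>d-1$. So $\dim_{\cH}\mathcal E_1\le d-1$.

Let $Z\notin\mathcal E_0\cup\mathcal E_1$ be a point of the support, with $\theta(Z,\rho)-\Theta(Z)=O(\rho^{2\alpha})$. By \eqref{pinch}, for each fixed $R$,
\begin{equation}\label{normal}
\int_{\bB_R}|X^\perp|\,d\|V_{Z,\rho}\|=O(\rho^\alpha).
\end{equation}
Integrating \eqref{flow} shows that $\|V_{Z,\rho}\|$ converges as $\rho\to0$. An integral varifold is determined by its weight, so the varifold tangent cone $\bC_Z$ is unique. Moreover, for small $\rho$ and all Lipschitz $f$ supported in $\bB_2$,
\begin{equation}\label{conv}
\Big|\int f\,d\|V_{Z,\rho}\|-\int f\,d\|\bC_Z\|\Big|\le C\rho^\alpha\Lip f .
\end{equation}
Taking $f$ to be a cutoff function times $\dist^2(\cdot,\spt\bC_Z)$ gives \eqref{rate}. The uniform choice of $\alpha$ at $\cH^s$-a.e.\ point is provided by Proposition~\ref{decay}.

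It remains to see that $T_{Z,\rho}$ converges as a current. For a test form $\omega$, since $\partial T=0$,
\[\big|\rho\,\partial_\rho T_{Z,\rho}(\omega)\big|=\big|T_{Z,\rho}(\iota_Xd\omega)\big|\le\int|d\omega|\,|X^\perp|\,d\|T_{Z,\rho}\| .\]
This is $O(\rho^\alpha)$ by \eqref{normal}, so the limit exists. We set $\mathcal E=\mathcal E_0\cup\mathcal E_1\cup\bigcup_q\mathcal F_q$. By Proposition~\ref{slow}, $\dim_{\cH}\mathcal E\le n-3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
Let $Z\in\mathcal B$ have density $q$. By \eqref{rate}, $\beta(Z)>0$, and since $Z\notin\mathcal F_q$ we have $\beta(Z)\ge1/q$. If the inequality is strict, (ii) is immediate. If equality holds, (ii) follows from Lemma~\ref{freq}.

To prove (i), define for $Z\in\mathcal S$ the seminorm
\[|e|_Z=\sup\Big\{\int\partial_ef\,d\|\bC_Z\|:f\in C_c^2(\bB_1),\ |\nabla^2f|\le1\Big\}.\]
It vanishes exactly when $e$ lies in every plane of $\bC_Z$, that is, when $e\in L_Z$. Hence $|e|_Z\ge c_Z\dist(e,L_Z)$ for some $c_Z>0$. We can write $\mathcal S$ as a countable union of sets $S$, on each of which $c_Z$ is bounded below and \eqref{conv} holds with the same $C$, the same $\alpha<1$ and the same range of $\rho$.

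Let $Z,Z'\in S$, with $\rho=|Z'-Z|>0$ in this range, and put $e=(Z'-Z)/\rho$. Let $\mu'$ be the translate of $\|\bC_{Z'}\|$ by $e$. Applying \eqref{conv} at both points gives
\[\Big|\int h\,d\|\bC_Z\|-\int h\,d\mu'\Big|\le C\rho^\alpha\Lip h\qquad\text{whenever }\spt h\subset\bB_1 .\]

First take $h=\partial_{e'}f$, with $e'\in L_{Z'}$ a unit vector. Then $\int h\,d\mu'=0$, so $|e'|_Z\le C\rho^\alpha$. Next take $h=nf+(X-e)\cdot\nabla f$. The measure $\mu'$ is conical about $e$ and $\|\bC_Z\|$ is conical about $0$. So $\int h\,d\mu'=0$ and $\int h\,d\|\bC_Z\|=-\int\partial_ef\,d\|\bC_Z\|$, whence $|e|_Z\le C\rho^\alpha$. Therefore
\[\dist(Z'-Z,L_Z)\le C|Z'-Z|^{1+\alpha},\qquad\|\pi_{L_Z}-\pi_{L_{Z'}}\|\le C|Z'-Z|^\alpha ,\]
where $\pi_L$ is the orthogonal projection onto $L$.

It follows that each subset of $S$ of sufficiently small diameter is the graph, over a subset of one $L_Z$, of a function satisfying the hypotheses of Whitney's $C^{1,\alpha}$ extension theorem \cite[Chapter~VI]{Ste}. This proves (i).
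\end{proof}

\end{document}
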